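\documentclass{amsart}

\usepackage{amsmath,amssymb,mathtools}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\vcentcolon=}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title[Minkowski Content for Conformal Fractals]{Minkowski Content for Conformal Fractals with Overlaps, Cusps and Critical Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the (local) Minkowski content exists for a general class of non-lattice approximately self-similar subsets of $\R^d$. No separation condition, Markov partition or uniform expansion is assumed. There are three applications. First, the limit set of a non-lattice conformal graph directed system with arbitrary overlaps has a finite Minkowski content, and its local content is a multiple of the packing measure. Second, the limit set of every non-elementary geometrically finite Kleinian group is Minkowski measurable, in every dimension. Third, the Julia set of every geometrically finite or topologically Collet--Eckmann rational map is Minkowski measurable. For these limit sets and Julia sets this establishes the Minkowski measurability which Lapidus conjectured for approximately self-similar sets in 1993.
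\end{abstract}

\maketitle

\section{Introduction}

This article concerns the existence of the Minkowski content
\[
 \mathcal M(F)=\lim_{\eps\to0}\eps^{\delta-d}\lambda(F_\eps)
\]
for sets $F\subset\R^d$ of dimension $\delta$ that are generated by conformal maps. Here $\lambda(F_\eps)$ is the volume of the $\eps$-neighbourhood of $F$. Existence has so far been derived from renewal theorems, which require a decomposition of $F$ into essentially disjoint copies. We show that much less is needed. In the non-lattice case it suffices, roughly speaking, that most small balls meeting $F$ contain some conformal copy of a fixed piece of $F$ of comparable size.

The question comes from the Weyl--Berry problem. If $F\subset\R$ is Minkowski measurable, then its content determines the second term of the eigenvalue counting function of the complementary intervals \cite{LP}. Lapidus conjectured that a non-degenerate self-similar set with the open set condition (OSC) is Minkowski measurable precisely in the non-lattice case. He made a corresponding conjecture for `approximately' self-similar sets, a notion which he left undefined \cite[Conjs.~3 and 4]{Lap}.

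Under the OSC, non-lattice self-similar sets are Minkowski measurable. This was proved in \cite{Fal95}, \cite{Lap} on the line and by Gatzouras \cite{Gat} in $\R^d$. Kesseb\"ohmer and Kombrink \cite{KK12}, \cite{KK15} used Lalley's renewal theorems \cite{Lal} to treat conformal graph directed systems (cGDS) on the line, and with them Fuchsian groups of Schottky type. Self-conformal sets in higher dimensions are studied in \cite{Bohl}, \cite{Kom}, and infinite systems, including the Apollonian gasket, in \cite{KK17}. All these works assume the OSC. For the lattice half of the conjecture, which we do not address, see \cite{FL}, \cite{KPW}, \cite{KW}. For general overlapping systems, geometrically finite groups and non-uniformly hyperbolic rational maps, the results known to us concern the Minkowski dimension \cite{Bis}, \cite{Fal89}, \cite{GS}, \cite{SU} or the counting of orbits \cite{PoU}, \cite{Rob}.

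We give a definition of approximate self-similarity and prove that every non-lattice set of this kind has a local Minkowski content (Thm.~\ref{thm:main}). From this we deduce the following.
\begin{enumerate}
\item The Minkowski content of a non-lattice self-conformal set exists without any separation condition, also when overlaps lower the dimension (Thm.~\ref{thm:cGDS}). In the standard families of overlapping self-similar sets of non-critical dimension it is almost surely positive (Thm.~\ref{thm:generic}).
\item Limit sets of non-elementary geometrically finite Kleinian groups are Minkowski measurable, in all dimensions and for cusps of all ranks (Thm.~\ref{thm:Klein}). Among finitely generated groups of the second kind in $\mathrm{PSL}_2(\mathbb C)$ this property characterises geometric finiteness (Cor.~\ref{cor:Klein}).
\item Julia sets of geometrically finite and of topologically Collet--Eckmann rational maps are Minkowski measurable. The content exists for a further class of maps, on which no expansion is imposed (Thm.~\ref{thm:Julia}). In particular it exists for every real quadratic polynomial (Cor.~\ref{cor:quad}).
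\end{enumerate}
Without separation the content may vanish (Ex.~\ref{ex:overlap}), so existence and positivity have to be kept apart. Our method does not give a formula for the content.

Let us describe the proof for a self-similar set. Put $U(t)\defeq\ee^{(d-\delta)t}\lambda(F_{\ee^{-t}})$ and $L\defeq\limsup_{t\to\infty} U(t)$. Choose disjoint copies of $F$ greedily, starting from size $\ee^{-T}$. They need not cover $F$, but they approximate it well enough to bound $U(T+S)$ by an average, of total weight at most one, of values $U(S-s)$. For fixed $T$, a maximum principle then produces arbitrarily long intervals on which $U$ is close to $L$. Now let $T$ be the starting point of such an interval. The same inequality becomes a lower bound for averages of $U$ near $S$, and $S$ is an arbitrary large number. This forces $U\to L$.

The maximum principle is that of Erd\H os, Feller and Pollard \cite{EFP}, and the use of embedded copies goes back to Falconer's implicit method \cite{Fal89}. The second use of the inequality replaces the renewal equation and appears to be new. Further ideas that we borrow are credited where they occur.

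Sec.~\ref{sec:def} contains the definitions, Sec.~\ref{sec:results} the results and Sec.~\ref{sec:examples} some examples. After the preparations of Sec.~\ref{sec:prelim} we prove the general theorem in Sec.~\ref{sec:proof} and the applications in Sec.~\ref{sec:special}.

\section{Approximately Self-Similar Sets}\label{sec:def}

Throughout, $F\subset\R^d$ is compact, $\rho(y)\defeq\dist(y,F)$, and $\lambda$ is Lebesgue measure. We write $X_\eps\defeq\{y\mid\dist(y,X)\le\eps\}$. Balls are open, and $tB$ is the ball concentric with $B$ with $t$ times its radius. A map $g$ on an open set is \emph{conformal} if it is injective and $\mathcal C^1$ and its derivative is everywhere a similarity. The ratio of that similarity is denoted by $|g'|$.

Fix $\delta\in(0,d)$ and a non-zero finite Borel measure $\nu$ on $F$. A conformal map $g$ defined near a compact set $X\subset F$ is \emph{compatible on $X$} if $g(X)\subset F$ and
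\begin{equation}\label{eq:conformal}
 \nu(gE)=\int_E|g'|^\delta\dd\nu\qquad\text{for all Borel sets }E\subset X.
\end{equation}

\begin{definition}[Approximately self-similar set]\label{def:AS}
Let $\lambda(F)=0$. We call $(F,\nu)$ \emph{approximately self-similar with exponent $\delta$} if there are a compact set $A\subset F$ with more than one point, a bounded domain $W\supset A$ and a countable family $\Phi$ of conformal maps on $W$ with the following properties. The sets $\phi(A)$, $\phi\in\Phi$, are called \emph{copies}, and $r_\phi\defeq\sup_W|\phi'|$ is the \emph{size} of $\phi(A)$.
\begin{itemize}
\item[(A1)] Every $\phi\in\Phi$ is compatible on $A$, and the functions $\ln|\phi'|$ satisfy a common H\"older condition on $W$.
\item[(A2)] Up to a $\nu$-null set, $F$ is covered by countably many sets $g(X)$, where $X\subset A$ is compact and $g$ is compatible on $X$.
\item[(A3)] There is $C_0\ge2$ such that
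\[
 \lim_{k\to\infty}\limsup_{\eps\to0}\eps^{\delta-d}\lambda(Z_k\cap F_\eps)=0,
\]
where $Z_k$ is the set of all $y\notin F$ for which $B(y,C_0\rho(y))$ contains no copy of size at least $\rho(y)/k$.
\end{itemize}
\end{definition}

Copies may overlap in any way, and $F$ may be strictly larger than a copy near each of its points. The sets $Z_k$ make room for cusps and critical points.

\begin{definition}[Non-lattice]\label{def:NL}
We call $(F,\nu)$ \emph{non-lattice} if the above data can be chosen such that $\Phi$ contains a semigroup $\Phi_0$ with the following properties. Each $\phi\in\Phi_0$ maps $W$ into $W$ and $A$ into $A$ and is a contraction of $A$, with fixed point $x_\phi$. The numbers $\ln|\phi'(x_\phi)|$, $\phi\in\Phi_0$, generate a dense subgroup of $\R$.
\end{definition}

We next describe the three classes to which these notions will be applied.

\begin{definition}[cGDS]\label{def:cGDS}
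A \emph{cGDS} consists of a finite strongly connected directed multigraph, a bounded domain $W_v\subset\R^d$ for each vertex $v$, and a conformal contraction $\phi_e\colon W_{v'}\to W_v$ for each edge $e$ from $v$ to $v'$. We require that $\phi_e(W_{v'})$ is relatively compact in $W_v$ and that $\ln|\phi_e'|$ is H\"older continuous. The \emph{limit set} is $F\defeq\bigcup_vF_v$, where $F_v\subset W_v$ are the non-empty compact sets with $F_v=\bigcup_{e\colon v\to v'}\phi_e(F_{v'})$. We assume that $F$ is infinite. The system is \emph{non-lattice} if the numbers $\ln|\phi_\omega'(x_\omega)|$ generate a dense subgroup of $\R$, where $\phi_\omega$ runs through the compositions along closed paths and $x_\omega$ is the fixed point of $\phi_\omega$.
\end{definition}

In contrast to \cite{KK15}, the OSC is not part of this definition. The non-lattice condition is the periodic orbit form of the one used there.

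A \emph{Kleinian group} is a discrete group of M\"obius transformations of $\R^d\cup\{\infty\}$, $d\ge1$. Geometric finiteness is understood in the sense of \cite{Bow}: every limit point is conical or bounded parabolic.

Let $f$ be a rational map of degree at least two with Julia set $F$. It is \emph{geometrically finite} if each critical point in $F$ has a finite forward orbit; parabolic cycles are allowed. It is \emph{topologically Collet--Eckmann (TCE)} if there are $C,r_0>0$ and $\theta<1$ such that, for all $x\in F$ and $n\in\mathbb N$, each component of $f^{-n}(B(x,r_0))$ has diameter at most $C\theta^n$. Equivalent definitions are given in \cite{PRS}.

For limit sets of groups and for Julia sets we always assume that $\infty\notin F$. Unless $F$ is the whole sphere, this is achieved by a M\"obius change of coordinates.

\section{Main Results}\label{sec:results}

\subsection{The General Theorem}
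If the measures $\eps^{\delta-d}\lambda(F_\eps\cap\cdot)$ converge weakly to a finite measure as $\eps\to0$, then the limit $\mathcal M(F,\cdot)$ is the \emph{local Minkowski content} of $F$ in dimension $\delta$. Its total mass is $\mathcal M(F)$. The set $F$ is \emph{Minkowski measurable} if $\mathcal M(F)$ exists in $(0,\infty)$. We write $\dim_H$ for Hausdorff dimension, and $\mathcal H^\delta$ and $\mathcal P^\delta$ for Hausdorff and packing measure.

\begin{theorem}\label{thm:main}
Let $(F,\nu)$ be approximately self-similar with exponent $\delta$ and non-lattice. Then the local Minkowski content of $F$ in dimension $\delta$ exists, and
\[
 \mathcal M(F,\cdot)=L\,\nu\qquad\text{for some }L\in[0,\infty).
\]
Moreover, $L>0$ if and only if there is a $C<\infty$ with
\begin{equation}\label{eq:pos}
 \limsup_{\eps\to0}\nu\{x\in F\mid\nu(B(x,\eps))\le C\eps^\delta\}>0.
\end{equation}
\end{theorem}

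\subsection{Overlaps, Cusps and Critical Points}
In the next four theorems $\delta\defeq\dim_HF$.

\begin{theorem}[cGDS]\label{thm:cGDS}
The limit set $F$ of any non-lattice cGDS in $\R^d$ has a local Minkowski content, and this is a multiple of $\mathcal P^\delta(F\cap\cdot)$. If $\mathcal H^\delta(F)>0$, then $F$ is Minkowski measurable.
\end{theorem}

\begin{theorem}[Typical self-similar sets]\label{thm:generic}
Let $O_1,\dots,O_n$ be orthogonal maps of $\R^d$, and let $r_1,\dots,r_n\in(0,1/2)$ be numbers whose logarithms generate a dense subgroup of $\R$. Suppose that the solution $s$ of $\sum_ir_i^s=1$ differs from $d$. Then for Lebesgue almost all $(a_1,\dots,a_n)\in\R^{dn}$ the attractor $F$ of the maps $x\mapsto r_iO_ix+a_i$ is Minkowski measurable, with $\delta=\min\{s,d\}$.
\end{theorem}

\begin{theorem}[Kleinian groups]\label{thm:Klein}
The limit set $F\subset\R^d$ of a non-elementary geometrically finite Kleinian group is Minkowski measurable. Its local Minkowski content exists and is a multiple of the Patterson--Sullivan measure.
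\end{theorem}

\begin{theorem}[Rational maps]\label{thm:Julia}
Let $F\subset\mathbb C$ be the Julia set of a rational map $f$.
\begin{enumerate}
\item\label{J:meas} If $f$ is geometrically finite or TCE, then $F$ is Minkowski measurable. Its local Minkowski content exists and is a multiple of the $\delta$-conformal measure.
\item\label{J:exist} Suppose that every Fatou component lies in the basin of an attracting cycle and has a boundary point outside the closure of the post-critical set. Then the Minkowski dimension of $F$ exists and equals $\delta$, and the local Minkowski content of $F$ exists.
\end{enumerate}
\end{theorem}

All conformal measures are taken with respect to the Euclidean metric.

\subsection{Consequences}

\begin{corollary}\label{cor:Klein}
A finitely generated non-elementary Kleinian group in $\mathrm{PSL}_2(\mathbb C)$ with limit set $F\subset\mathbb C$ is geometrically finite if and only if $F$ is Minkowski measurable.
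\end{corollary}

\begin{proof}
One direction is Thm.~\ref{thm:Klein}. In the geometrically infinite case $F$ has dimension two \cite{BJ} and area zero \cite{Agol}, \cite{CG}, \cite{Can}, so that $\mathcal M(F)=0$.
\end{proof}

\begin{corollary}\label{cor:quad}
The Julia set of $z^2+c$ has a local Minkowski content for every $c\in\R$. It is Minkowski measurable for Lebesgue almost every $c\in\R$, and for almost every $c$ in the boundary of the Mandelbrot set with respect to harmonic measure.
\end{corollary}

\begin{proof}
Let $c\in\R$ and suppose that the map is not geometrically finite. Then $c>-2$, so $F\not\subset\R$, whereas the critical orbit is real. Hence there is no Siegel disc, and the basin of $\infty$ is the only Fatou component. Thus Thm.~\ref{thm:Julia}\ref{J:exist} applies. For both measures on the parameter space, almost every map is hyperbolic or Collet--Eckmann \cite{AM}, \cite{GSw}, \cite{Smi}, and therefore TCE \cite{PR}.
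\end{proof}

The theorem of Lapidus and Pomerance \cite[Cor.~2.3]{LP} turns Thm.~\ref{thm:Klein} into a two-term Weyl law.

\begin{corollary}
Let $F\subset\R$ be the limit set of a finitely generated non-elementary Fuchsian group, and let $\Omega$ be the union of the bounded components of $\R\setminus F$. As $t\to\infty$, the number of Dirichlet eigenvalues of $\Omega$ below $t$ is
\[
 \pi^{-1}\lambda(\Omega)\,t^{1/2}+2^{\delta-1}\pi^{-\delta}(1-\delta)\,\zeta(\delta)\,\mathcal M(F)\,t^{\delta/2}+o(t^{\delta/2}),
\]
where $\zeta$ is the Riemann zeta-function and $0<\mathcal M(F)<\infty$.
\end{corollary}

\section{Examples}\label{sec:examples}

\begin{example}[Overlaps]\label{ex:overlap}
The attractor of $\{x/3,\ (x+3t)/4,\ (x+4)/5\}$ has a Minkowski content for every $t\in\R$. By Thm.~\ref{thm:generic} and affine invariance it is Minkowski measurable for almost every $t$.

The case $s=d$ cannot be admitted in Thm.~\ref{thm:generic}. Consider the planar attractor of three homotheties with ratios $1/2,1/3,1/6$ and non-collinear fixed points. It is a purely unrectifiable set of positive and finite length. By the projection theorems of Marstrand and Besicovitch \cite[Ch.~6]{FalBook}, almost every orthogonal projection of it has dimension one and measure zero. These projections are non-lattice self-similar sets with content zero.
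\end{example}

\begin{example}[Cusps]
Thm.~\ref{thm:Klein} applies to the Hecke groups generated by $z\mapsto z+a$ and $z\mapsto-1/z$ with $a>2$, to all finitely generated quasi-Fuchsian groups, and to the Apollonian gasket. For the gasket we recover the measurability proved in \cite{KK17}.
\end{example}

\begin{example}[Parabolic and critical points]
The Julia sets of $z^2+1/4$ and $z^2+\mathrm i$ are Minkowski measurable. The Julia set of the Feigenbaum polynomial has a Minkowski content by Cor.~\ref{cor:quad}. We do not know whether that content is positive.
\end{example}

\section{Preliminaries}\label{sec:prelim}

In this section and the next, $(F,\nu)$ is approximately self-similar. The letters $c,C$ denote positive constants which may change from line to line, and $a\asymp b$ means $ca\le b\le Ca$.

\subsection{Distortion and Volume Bounds}
If $g$ is conformal on $B(x,t)$ and $m\le|g'|\le M$ there, then lifting radial segments gives
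\begin{equation}\label{eq:balls}
 B(gx,mt)\subset g(B(x,t))\subset B(gx,Mt).
\end{equation}
By (A1) we have $|\phi'|\asymp r_\phi$ on $W$, and (A2) implies $\nu(A)>0$. Hence, uniformly in $\phi\in\Phi$ and $x,y\in A$,
\begin{equation}\label{eq:size}
 |\phi x-\phi y|\asymp r_\phi|x-y|,\qquad\nu(\phi A)\asymp r_\phi^\delta.
\end{equation}

\begin{lemma}\label{lem:bounded}
We have $\lambda(F_\eps)\le C\eps^{d-\delta}$ for $\eps\le1$.
\end{lemma}

\begin{proof}
Fix $k$ such that $\lambda(Z_k\cap F_r)\le r^{d-\delta}$ for all small $r$. Take a maximal $2C_0r$-separated subset of $\{r/2<\rho\le r\}\setminus Z_k$. Its points yield disjoint copies of measure at least $cr^\delta$, so it has at most $Cr^{-\delta}$ elements. Hence $\lambda\{r/2<\rho\le r\}\le Cr^{d-\delta}$. Now sum over $r=2^{-j}\eps$, $j\ge0$.
\end{proof}

\subsection{Parallel Sets of Variable Width}
Let $\mathcal C$ be the space of bounded uniformly continuous real functions on $\R^d$, with the supremum norm. For $u\in\mathcal C$ and $X\subset F$ put
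\[
 X^u\defeq\{y\mid\dist(y,X)\le\ee^{-u(y)}\},\qquad
 Q(X,u)\defeq\int_{X^u}\ee^{du}\dd\lambda,\qquad
 N(X,u)\defeq\int_X\ee^{\delta u}\dd\nu.
\]
For the constant function $t=-\ln\eps$ we have $\ee^{-\delta t}Q(X,t)=\eps^{\delta-d}\lambda(X_\eps)$. By Lem.~\ref{lem:bounded}, $F$ can be covered by $C\eps^{-\delta}$ balls of radius $\eps\le1$. Together with \eqref{eq:size} this gives, for $t\ge0$,
\begin{equation}\label{eq:crude}
 Q(X,u+t)\le C_u\ee^{\delta t},\qquad
 Q(\phi A,u+t)\le C_{u,k}\,\ee^{\delta t}N(\phi A,u)\quad\text{if }r_\phi\ge\ee^{-t}/k.
\end{equation}

A sequence $(u_n)$ in $\mathcal C$ is \emph{admissible} if it is uniformly equicontinuous and $\inf u_n\to\infty$. The first part of the next lemma is a local form of Kneser's inequality \cite{Kne}.

\begin{lemma}\label{lem:Q}
Let $(u_n)$ and $(v_n)$ be admissible.
\begin{enumerate}
\item\label{Q:cont} If $X_n\subset F$ is compact and $|u_n-v_n|\le a+o(1)$ uniformly on $X_n$, then
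\[Q(X_n,v_n)\le(\ee^{2da}+o(1))\,Q(X_n,u_n).\]
\item\label{Q:conf} Let $X\subset A$ be compact. Let either $g_n\in\Phi$ for all $n$, or $g_n=g$ for a fixed $g$ compatible on $X$. If $v_n=u_n\circ g_n+\ln|g_n'|+o(1)$ uniformly on $X$, then
\[Q(g_nX,u_n)=(1+o(1))\,Q(X,v_n).\]
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{Q:cont} Fix $b>\ee^a$. Let $\pi y$ be a Borel choice of a point of $X_n$ nearest to $y$, and put $Ky\defeq\pi y+(y-\pi y)/b$. Since $\langle\pi y-\pi z,y-z\rangle\ge0$, we have $|Ky-Kz|\ge|y-z|/b$. Thus $\lambda(K^{-1}E)\le b^d\lambda(E)$ for all Borel sets $E$. For large $n$ and $y\in X_n^{v_n}$, equicontinuity gives $|v_n(y)-u_n(Ky)|\le\ln b$, and in particular $Ky\in X_n^{u_n}$. Therefore $Q(X_n,v_n)\le b^{2d}Q(X_n,u_n)$.

\ref{Q:conf} By \eqref{eq:balls} and the equicontinuity of $\ln|g_n'|$, for each $a>0$ and all large $n$,
\[
 g_n(X^{v_n+a})\subset(g_nX)^{u_n}\subset g_n(X^{v_n-a}).
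\]
Change variables, apply \ref{Q:cont}, and let $a\to0$.
\end{proof}

\subsection{Multipliers}
The following observation will be used to check the non-lattice condition.

\begin{lemma}\label{lem:mult}
Let $\Phi_0$ be as in Def.~\ref{def:NL}, except that density is not assumed. Suppose that $\psi_n\defeq\alpha\circ\gamma^n\circ\beta\in\Phi_0$ for all large $n$, where $\alpha,\beta,\gamma$ are conformal, $\alpha$ and $\gamma$ are defined near a fixed point $q$ of $\gamma$, and $\gamma^n\circ\beta\to q$ uniformly on $A$. Then $\ln|\gamma'(q)|$ lies in the closed group generated by the numbers $\ln|\phi'(x_\phi)|$, $\phi\in\Phi_0$.
\end{lemma}

\begin{proof}
The fixed points $x_n$ of $\psi_n$ tend to $x\defeq\alpha(q)$. By (A1) it follows that $\ln|\psi_n'(x_n)|=\ln|\psi_n'(x)|+o(1)$. By the chain rule, $|\psi_{n+1}'(x)|/|\psi_n'(x)|\to|\gamma'(q)|$.
\end{proof}

\section{Proof of Thm.~\ref{thm:main}}\label{sec:proof}

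For $\phi\in\Phi$ extend the restriction of $\ln(|\phi'|/r_\phi)$ to $A$ to a function $u_\phi\in\mathcal C$. We do this in such a way that all $u_\phi$ satisfy a common H\"older condition and vanish outside a common compact set. The closure $\mathcal U$ of $\{u_\phi\mid\phi\in\Phi\}$ in $\mathcal C$ is then compact. Define
\[
 R(u)\defeq\frac{Q(A,u)}{N(A,u)},\qquad L\defeq\limsup_{t\to\infty}\sup_{w\in\mathcal U}R(w+t).
\]
By \eqref{eq:crude}, $L$ is finite. By Lem.~\ref{lem:Q}\ref{Q:cont}, admissible sequences satisfy
\begin{equation}\label{eq:R}
 R(v_n)\le(\ee^{3da}+o(1))R(u_n)\qquad\text{if }|u_n-v_n|\le a+o(1)\text{ on }A.
\end{equation}

\subsection{The Greedy Selection}
Let $X\subset Y\subset F$ be compact, where $X$ may be empty, and let $T\ge0$. Call $\phi\in\Phi$ a \emph{candidate} if $r_\phi\le\ee^{-T}$ and $\phi(A)\subset Y_{\ee^{-T}}\setminus X$. For $j=0,1,2,\dots$ in turn, select a maximal set of candidates with $2^{-j-1}<\ee^Tr_\phi\le2^{-j}$ whose copies are disjoint from each other and from all copies selected before. By \eqref{eq:size} each of these sets is finite. Let $\Psi(X,Y,T)$ be the family of all selected maps. The copy of any candidate meets a selected copy of at least half its size.

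\begin{lemma}\label{lem:greedy}
For $u\in\mathcal C$ and $\eta>0$ there are $k$ and $S_0$, independent of $X$, $Y$ and $T$, such that for all $t\ge T+S_0$
\begin{equation}\label{eq:greedy}
 Q(Y,u+t)\le Q(X,u+t)+\sum_{\substack{\phi\in\Psi(X,Y,T)\\ r_\phi\ge\ee^{-t}/k}}Q(\phi A,u+t)+\eta\,\ee^{\delta t}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\eps\defeq\ee^{-t}$ and $M\defeq\ee^{\|u\|}$. We choose a small $\theta>0$, then a large $k_1$, and then a large $S_0$. Every $y\in Y^{u+t}$ satisfies $\rho(y)\le\ee^{-u(y)}\eps\le M\eps$. We divide these points into three classes.

The first class consists of the points with $\rho(y)\le\theta\eps$. By Lem.~\ref{lem:bounded} it contributes at most $C\theta^{d-\delta}\ee^{\delta t}$ to $Q(Y,u+t)$.

For any other $y$, let $y'$ be the point with $\rho(y')=\theta\eps$ on a shortest segment from $y$ to $F$. The second class consists of those $y$ for which $B(y',\theta\eps/2)\subset Z_{k_1}$. Taking a maximal $\theta\eps$-separated set of such points $y'$, we see that this class has outer measure at most $C(M/\theta)^d\lambda(Z_{k_1}\cap F_{2\theta\eps})$. By (A3) it contributes at most $\eta\ee^{\delta t}/3$ when $k_1$ and $S_0$ are large.

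For each remaining $y$, the ball $B(y',2C_0\theta\eps)$ contains a copy of size at least $\theta\eps/(2k_1)$. If $S_0$ is large, this copy either meets $X$ or belongs to a candidate. Put $k\defeq4k_1/\theta$, and let $X'$ be the union of $X$ and the finitely many selected copies of size at least $\eps/k$. Then the copy meets $X'$, and so
\[
 \dist(y,X')\le\rho(y)+2C_0\theta\eps\le\ee^{a-u(y)}\eps,\qquad\text{where }a\defeq2C_0M\theta.
\]
Hence the third class contributes at most $\ee^{da}Q(X',u+t-a)$. By Lem.~\ref{lem:Q}\ref{Q:cont} and \eqref{eq:crude}, this is at most $Q(X',u+t)+C\theta\ee^{\delta t}$ for large $t$, uniformly in $X'$. As $Q$ is subadditive in its first argument, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:upper}
For compact $X\subset Y\subset F$ and $u\in\mathcal C$,
\[
 \limsup_{t\to\infty}\ee^{-\delta t}\big(Q(Y,u+t)-Q(X,u+t)\big)\le L\,N(Y\setminus X,u).
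\]
Consequently, if $t_n\to\infty$ and $\ee^{-\delta t_n}Q(Y,u+t_n)\to LN(Y,u)$, then the same holds with $X$ in place of $Y$.
\end{lemma}

\begin{proof}
Fix $a>0$. If $T$ is large, then $u$ varies by at most $a$ on $\phi(A)$ for each $\phi\in\Psi\defeq\Psi(X,Y,T)$. On $A$ the function $u\circ\phi+\ln|\phi'|$ is then within $a$ of $u_\phi$ plus a constant. So Lem.~\ref{lem:Q}\ref{Q:conf}, \eqref{eq:conformal} and \eqref{eq:R} give
\[
 \limsup_{t\to\infty}\ee^{-\delta t}Q(\phi A,u+t)\le\ee^{3da}L\,N(\phi A,u).
\]
The selected copies are disjoint, whence $\sum_{\phi\in\Psi}N(\phi A,u)\le N((F\cap Y_{\ee^{-T}})\setminus X,u)$. By \eqref{eq:crude} we may therefore take the upper limit in \eqref{eq:greedy} term by term. Letting $\eta\to0$, $T\to\infty$ and $a\to0$ proves the inequality. For the last assertion apply it to $X\subset Y$ and to $\varnothing\subset X$.
\end{proof}

In particular,
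\begin{equation}\label{eq:total}
 \limsup_{\eps\to0}\eps^{\delta-d}\lambda(F_\eps)\le L\,\nu(F).
\end{equation}
If $L=0$, this proves the existence statement of the theorem. In the next two lemmas we assume that $L>0$ and that $(F,\nu)$ is non-lattice.

\subsection{The Maximum Principle}

\begin{lemma}\label{lem:long}
There are $u^*\in\mathcal U$ and $T_m\to\infty$ such that $R(u^*+T_m+S)\to L$ as $m\to\infty$, for every $S\ge0$.
\end{lemma}

\begin{proof}
By compactness and \eqref{eq:R} there are $u_0\in\mathcal U$ and $t_n\to\infty$ with $R(u_0+t_n)\to L$. Let $\Sigma$ be the set of all $u\in\mathcal C$ with $R(u+t_n)\to L$. By \eqref{eq:R}, membership in $\Sigma$ depends only on the restriction of $u$ to $A$.

Let $\psi\in\Phi_0$. Applying Lem.~\ref{lem:upper} to $\psi(A)\subset A$, and then Lem.~\ref{lem:Q}\ref{Q:conf}, we obtain
\begin{equation}\label{eq:Sigma}
 u_0\circ\psi+\ln|\psi'|\in\Sigma.
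\end{equation}

Fix $m\in\mathbb N$. Choose $\phi_1,\dots,\phi_q\in\Phi_0$, with fixed points $x_i$, such that the positive numbers $a_i\defeq-\ln|\phi_i'(x_i)|$ generate a $1/(3m)$-dense subgroup of $\R$. By the H\"older condition, $\ln|(\phi_i^n)'|+na_i$ converges uniformly on $A$ to a continuous function $h_i$. For $\psi=\phi_1^{n_1}\circ\dots\circ\phi_q^{n_q}$ it follows that
\[
 u_0\circ\psi+\ln|\psi'|+\sum_in_ia_i\longrightarrow u_0(x_1)+\sum_{i<q}h_i(x_{i+1})+h_q
\]
uniformly on $A$ as $\min_in_i\to\infty$. Since $\psi\in\Phi$, the limit agrees on $A$ with some $w_m\in\mathcal U$ up to an additive constant. For any $n_0$, the sums $\sum_in_ia_i$ with all $n_i\ge n_0$ are $1/(2m)$-dense in a half-line. So by \eqref{eq:Sigma} there is an $s_m\in\R$ such that, for every $s\le s_m$, the function $w_m+s$ is within $1/m$ of an element of $\Sigma$ on $A$.

We apply \eqref{eq:R} to the points $s$ of a finite $1/m$-net of $[s_m-m,s_m]$. This gives an $n$ such that $T_m\defeq t_n+s_m-m\ge m$ and $R(w_m+s+t_n)\ge\ee^{-4d/m}L$ for all $s$ in the net. Pass to a subsequence along which $w_m\to u^*$. The assertion follows from \eqref{eq:R} and the definition of $L$.
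\end{proof}

\subsection{Convergence}
We now start the greedy selection at the times $T_m$.

\begin{lemma}\label{lem:conv}
There is a $v\in\mathcal U$ with $R(v+t)\to L$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Put $N^*\defeq N(A,u^*)$ and $\Psi_m\defeq\Psi(\varnothing,A,T_m)$, and fix $x_0\in A$. For $\phi\in\Psi_m$ let
\[
 s_\phi\defeq T_m+\ln r_\phi+u^*(\phi x_0)\le\|u^*\|.
\]
On the locally compact space $\mathcal U\times(-\infty,\|u^*\|]$ let $p_m$ be the sum, over $\phi\in\Psi_m$, of the point masses $N(\phi A,u^*)$ at $(u_\phi,s_\phi)$. The selected copies are disjoint and lie within $\ee^{-T_m}$ of $A$, so $p_m$ has total mass at most $N^*+o(1)$. After passing to a subsequence, $p_m$ converges vaguely to a finite measure $p$.

Fix $\eta>0$, take $k$ and $S_0$ from Lem.~\ref{lem:greedy} for $u=u^*$, and let $S\ge S_0$. Consider \eqref{eq:greedy} with $X=\varnothing$, $Y=A$, $T=T_m$ and $t=T_m+S$. Divide it by $\ee^{\delta t}$ and let $m\to\infty$. By Lem.~\ref{lem:long} the left-hand side tends to $LN^*$.

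The terms on the right with $s_\phi<-S/2$ also satisfy $s_\phi\ge-S-\ln k-\|u^*\|$. So the corresponding points $(u_\phi,s_\phi)$ lie in a compact set which does not depend on $m$. By \eqref{eq:crude} these terms contribute at most $C_{u^*,k}\,p\{s\le-S/2\}$ in the limit, and this tends to zero as $S\to\infty$.

For the other terms we have $s_\phi+S\ge S/2$ and, uniformly on $A$,
\[
 (u^*+t)\circ\phi+\ln|\phi'|=u_\phi+s_\phi+S+o(1)\qquad\text{as }m\to\infty.
\]
We apply Lem.~\ref{lem:Q}\ref{Q:conf} and \eqref{eq:conformal} to them. As $\eta$ was arbitrary, we arrive at
\begin{equation}\label{eq:key}
 LN^*\le\liminf_{S\to\infty}\limsup_{m\to\infty}\int_{\{s\ge-S/2\}}R(w+s+S)\dd p_m(w,s).
\end{equation}

The domain of integration is compact, and the integrand is at most $L+o(1)$ as $S\to\infty$, uniformly on it. Since $L>0$, it follows that $p\ne0$. Let $(v,s_0)$ be a point in the support of $p$, and suppose that $\liminf_{t\to\infty}R(v+t)<L$. By \eqref{eq:R} there are then a $b>0$, a relatively compact open neighbourhood $G$ of $(v,s_0)$ and arbitrarily large $S$ such that the integrand is at most $L-b$ on $G$. As $\liminf_mp_m(G)\ge p(G)>0$, the right-hand side of \eqref{eq:key} is at most $LN^*-b\,p(G)$. This is a contradiction.
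\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
Let $L>0$. By Lems.~\ref{lem:conv} and \ref{lem:upper}, $\ee^{-\delta t}Q(X,v+t)\to LN(X,v)$ for every compact $X\subset A$. Given such an $X$ and any $u\in\mathcal C$, choose finitely many disjoint compact subsets of $X$, of nearly full total measure, on each of which $u-v$ is nearly constant. Their neighbourhoods are eventually disjoint, so Lem.~\ref{lem:Q}\ref{Q:cont} gives $\liminf_t\ee^{-\delta t}Q(X,u+t)\ge LN(X,u)$. If $g$ is compatible on $X$, we take $u=\ln|g'|$ on $X$ and obtain from Lem.~\ref{lem:Q}\ref{Q:conf} that
\[
 \liminf_{\eps\to0}\eps^{\delta-d}\lambda((gX)_\eps)\ge L\,\nu(gX).
\]
By (A2), any open set $G$ contains finitely many disjoint sets of the form $g(X)$ whose total measure is arbitrarily close to $\nu(G)$. Hence $\liminf_\eps\eps^{\delta-d}\lambda(F_\eps\cap G)\ge L\nu(G)$. Together with \eqref{eq:total} this proves weak convergence to $L\nu$.

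If \eqref{eq:pos} holds, then along a sequence $\eps\to0$ any maximal $\eps$-separated subset of the set in \eqref{eq:pos} has at least $c\eps^{-\delta}$ points. Hence $L>0$.

Conversely, let $L>0$. By (A3) and Lem.~\ref{lem:bounded} there are $\theta$ and $k$ such that $\{\theta\eps<\rho\le\eps\}\setminus Z_k$ has volume at least $c\eps^{d-\delta}$ for small $\eps$. This yields $c\eps^{-\delta}$ copies of measure at least $c\eps^\delta$ with disjoint $\eps$-neighbourhoods. At least half of these neighbourhoods have measure at most $C\eps^\delta$, which gives \eqref{eq:pos}.
\end{proof}

\section{Proofs of Thms.~\ref{thm:cGDS} to \ref{thm:Julia}}\label{sec:special}

If $\dim_HF=d$, then the local Minkowski content exists and equals $\lambda(F\cap\cdot)$. For the existence statements we may therefore assume $\dim_HF<d$.

\subsection{Systems with Overlaps}

\begin{proof}[Proof of Thm.~\ref{thm:cGDS}]
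Fix a vertex $v$ and put $A\defeq F_v$ and $W\defeq W_v$. Let $\Phi$ consist of the compositions along paths ending in $v$, and $\Phi_0$ of those along non-trivial closed paths at $v$. The H\"older condition in (A1) follows from the chain rule. By strong connectedness, every ball of radius $r\le1$ centred in $F$ contains a copy of size at least $cr$. So for large $k$ the set $Z_k$ does not meet $F_1$, and (A3) holds.

To construct $\nu$ we argue as in \cite{Fal89}. Let $\phi_1(A),\dots,\phi_n(A)$ be disjoint copies in some $F_{v'}$, and let $\alpha$ be the composition along a fixed path from $v$ to $v'$. The maps $\alpha\circ\phi_i$ send $A$ to disjoint subsets of $A$, with lower Lipschitz constants at least $cr_{\phi_i}$. Their attractor has dimension at most $\delta$, so $\sum_i(cr_{\phi_i})^\delta\le1$ by \cite[Prop.~9.7]{FalBook}. It follows that $\delta>0$ and that the $\delta$-dimensional packing pre-measure of $F$ is finite. For a compact set, a finite packing pre-measure equals the packing measure \cite{FHW}. If it is zero, then $\mathcal M(F)=0$ and the existence statement is proved.

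Otherwise let $\nu\defeq\mathcal P^\delta(F\cap\cdot)$. Packing measure satisfies \eqref{eq:conformal} for every conformal map, so (A1) holds. The maps $\alpha^{-1}$ give (A2). Each closed path can be joined to $v$ in both directions, so $(F,\nu)$ is non-lattice by Lem.~\ref{lem:mult}. Thm.~\ref{thm:main} now applies. The last assertion follows from the general inequality $\mathcal M(F)\ge c\,\mathcal H^\delta(F)$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:generic}]
The following second moment estimate is of the kind used for packing measure in \cite{PSS}. Let $\pi_a$ be the coding map for the translation vector $a$, and $\mu_a$ the image of the Bernoulli measure with weights $r_i^s$. Put $I_a(\eps)\defeq(\mu_a\times\mu_a)\{|x-y|\le2\eps\}$, and restrict $a$ to a fixed ball.

Suppose that two infinite words $\xi,\xi'$ have longest common prefix $\omega$, with contraction ratio $r_\omega$. Since all $r_i<1/2$, the set of $a$ with $|\pi_a\xi-\pi_a\xi'|\le2\eps$ has measure at most $C(\eps/r_\omega)^d$; this is the transversality estimate of \cite{Fal88}, \cite{Sol}. The sum of $r_\omega^s$ over all words with $2^{-j-1}<r_\omega\le2^{-j}$ is bounded in $j$. With $\sigma\defeq\min\{s,d\}$, and because $s\neq d$, we get
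\[
 \int I_a(\eps)\dd a\le C\sum_{j\ge0}2^{-js}\min\{1,(2^j\eps)^d\}\le C\eps^\sigma.
\]
The Cauchy--Schwarz inequality for $y\mapsto\mu_a(B(y,\eps))$ gives $\lambda(F_\eps)\ge c\eps^d/I_a(\eps)$. By Fatou's lemma, $\limsup_\eps\eps^{\sigma-d}\lambda(F_\eps)>0$ for almost every $a$. We always have $\delta\le\sigma$, and by Thm.~\ref{thm:cGDS} the content in dimension $\delta$ exists and is finite. Hence $\delta=\sigma$ and the content is positive.
\end{proof}

\subsection{Branches}
We begin by treating groups and rational maps together. Let $F$ be the limit set of a non-elementary Kleinian group $\Gamma$ or the Julia set of a rational map $f$. If $f$ is conjugate to $z^{\pm n}$ or to plus or minus a Chebyshev polynomial, then $F$ is a circle, a circular arc or a segment, and Thm.~\ref{thm:Julia} is clear. We exclude these maps from now on.

In this subsection $\delta\in(0,d)$ and $\nu$ is a $\delta$-conformal measure on $F$. This means that \eqref{eq:conformal} holds for all $g\in\Gamma$, respectively for $g=f$ on all Borel sets where $f$ is injective. Any open set meeting $F$ has finitely many images under $\Gamma$, respectively one image under an iterate of $f$, which cover $F$. In particular $\nu$ has full support.

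A \emph{branch} on a ball $D$ is an element of $\Gamma$ without a pole in $D$, respectively a holomorphic map $\psi\colon D\to\mathbb C$ with $f^n\circ\psi=\mathrm{id}$ for some $n\ge0$. Branches are compatible and satisfy $\psi^{-1}(F)=F\cap D$. On each smaller concentric ball the functions $\ln|\psi'|$ are uniformly Lipschitz. For rational maps this is Koebe's theorem. For groups it follows from
\begin{equation}\label{eq:Moebius}
 |\gamma'(x)|=\frac{c_\gamma}{|x-a_\gamma|^2},\qquad|\gamma x-\gamma y|=\frac{c_\gamma|x-y|}{|x-a_\gamma|\,|y-a_\gamma|},\qquad a_\gamma\defeq\gamma^{-1}(\infty),
\end{equation}
which holds for all $\gamma$ outside the finite stabiliser of $\infty$.

Call $q\in F$ a \emph{regular periodic point} if it is a loxodromic fixed point, respectively a repelling periodic point outside the forward orbits of the critical points. Such a point is the attracting fixed point of a branch. Its images under the branches defined near it are dense in $F$.

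Fix a regular periodic point and a ball $W$ around it, so small that the iterates of the corresponding branch contract $2W$ to that point. Put $A\defeq F\cap\overline{\frac12W}$. Let $\Phi$ be the set of branches on $2W$, restricted to $W$. Every open set meeting $F$ contains some $\phi(2W)$. By compactness, for each $t>0$ there is a $c(t)>0$ such that
\begin{equation}\label{eq:everywhere}
 \text{each ball }B(x,t)\text{ with }x\in F\text{ contains some }\phi(2W)\text{ with }r_\phi\ge c(t).
\end{equation}

\begin{lemma}\label{lem:A12}
These data satisfy \textup{(A1)}, \textup{(A2)} and the non-lattice condition.
\end{lemma}

\begin{proof}
We have seen (A1). The covering property above gives (A2), because the images under $f^n$ of its critical points form a $\nu$-null set.

Let $\Phi_0$ consist of the $\phi\in\Phi$ with $\phi(2W)\subset\frac12W$ and $r_\phi\le1/2$. Let $q$ be any regular periodic point, with contracting branch $\gamma$. Choose $\beta\in\Phi$ mapping $2W$ close to $q$, and a branch $\alpha$ with $\alpha(q)\in\frac12W$. Then Lem.~\ref{lem:mult} applies to $\alpha\circ\gamma^n\circ\beta$. It remains to see that the numbers $\ln|\gamma'(q)|$ generate a dense subgroup of $\R$.

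For a non-elementary Kleinian group, the translation lengths of the loxodromic elements do not lie in a discrete subgroup \cite{Kim}. For a rational map which is not of monomial, Chebyshev or Latt\`es type, the finite characteristic exponents of the periodic points span an infinite-dimensional vector space over $\mathbb Q$ \cite{JXZ}. Latt\`es maps do not occur since $\infty\notin F$, and all but finitely many periodic points are regular.
\end{proof}

It remains to verify (A3) and \eqref{eq:pos}. Let $B$ be a ball centred in $F$ with $F\not\subset2B$; all balls called $B$ below are of this kind. Let $\mathcal B(B)$ be the set of branches on $4B$. For $\psi\in\mathcal B(B)$ write $r_\psi\defeq\sup_B|\psi'|$, and for $j\in\mathbb Z$ put
\[
 b_B(j)\defeq\sum\big\{r_\psi^\delta\mid\psi\in\mathcal B(B),\ \ee^{-j-1}<r_\psi\le\ee^{-j}\big\}.
\]

\begin{lemma}\label{lem:branch}
The following hold, with a constant $C_0$ which does not depend on $B$.
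\begin{enumerate}
\item\label{B:count} The sequence $b_B$ is bounded. If $\limsup_{j\to\infty}b_B(j)>0$, then \eqref{eq:pos} holds.
\item\label{B:good} For each $t>0$ there is a $k$ with $\psi(B\setminus F_t)\cap Z_k=\varnothing$ for all $\psi\in\mathcal B(B)$.
\item\label{B:transport} For Borel sets $E\subset B\setminus F$ and $\eps>0$,
\[
 \lambda\Big(F_\eps\cap\bigcup_{\psi\in\mathcal B(B)}\psi(E)\Big)\le C\eps^{d-\delta}\int_E\rho^{\delta-d}\dd\lambda.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{B:count} We claim that the sets $\psi(B\cap F)$ occurring in $b_B(j)$ have bounded overlap. Let $\psi_1z_1=\psi_2z_2$ with $z_1,z_2\in B\cap F$. By \eqref{eq:balls}, $\psi_1(B(z_1,c))\subset\psi_2(2B)$ for a fixed $c>0$.

In the group case $\psi_2^{-1}\circ\psi_1$ maps $B(z_1,c)$ into $2B$ with derivative $\asymp1$. So it lies in a compact set of M\"obius transformations, and hence in a fixed finite subset of $\Gamma$. In the rational case let $\psi_i$ invert $f^{n_i}$, where $n_1\le n_2$. Then $f^{n_2-n_1}(B(z_1,c))\subset2B$. Since high iterates map each disc of radius $c$ centred in $F$ over $F$, this bounds $n_2-n_1$. If $n_1=n_2$, then $\psi_1=\psi_2$. This proves the claim.

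The union of the sets in question therefore has measure $\asymp b_B(j)$, so $b_B$ is bounded. At each point $x$ of this union, $\nu(B(x,c\ee^{-j}))\le\nu(\psi(2B))\le C\ee^{-\delta j}$. This gives the second assertion.

\ref{B:good} By \eqref{eq:balls} we have $\rho(\psi z)\asymp r_\psi\rho(z)$ for $z\in B$, with universal constants. Let $\rho(z)>t$, and let $x\in F$ be nearest to $z$. Then $B(x,t)\subset3B$ contains some $\phi(2W)$ as in \eqref{eq:everywhere}. The map $\psi\circ\phi\in\Phi$ provides the required copy.

\ref{B:transport} If $\psi z\in F_\eps$, then $r_\psi\le C\eps/\rho(z)$. By \ref{B:count}, the sum of $r_\psi^d$ over these $\psi$ is at most $C(\eps/\rho(z))^{d-\delta}$. Integrate over $z\in E$.
\end{proof}

Parts \ref{B:good} and \ref{B:transport}, the latter applied to $E\cap B\cap F_t$ with small $t$, show that (A3) follows from the next condition.
\begin{itemize}
\item[(B)] There are finitely many balls $B$ and a Borel set $E\subset\R^d\setminus F$ with $\int_E\rho^{\delta-d}\dd\lambda<\infty$, such that each $y\notin F$ close to $F$ equals $\psi z$ for one of these balls, some $\psi\in\mathcal B(B)$ and some $z\in E\cap B$.
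\end{itemize}

\subsection{Kleinian Groups}

\begin{proof}[Proof of Thm.~\ref{thm:Klein}]
We use the following facts on geometrically finite groups. The critical exponent equals $\delta=\dim_HF$, we have $0<\delta<d$, and $2\delta$ exceeds the rank of each cusp \cite{Sul}, \cite{Tuk}. The number of orbit points in a hyperbolic ball of large radius $T$ is $\asymp\ee^{\delta T}$ \cite{Sul}, \cite{Rob}. Let $\nu$ be the Patterson--Sullivan measure.

Let $q$ be a parabolic fixed point of rank $l$ with stabiliser $\Gamma_q$, and let $\iota$ be the inversion in the unit sphere about $q$. The group $\iota\Gamma_q\iota$ consists of Euclidean isometries and acts cocompactly on an $l$-dimensional affine subspace $V$. The set $\iota(F\setminus\{q\})$ lies at bounded distance from $V$. Put
\[
 E_q(t)\defeq\{y\ne q\mid\dist(\iota y,V)>t\},
\]
which is empty if $l=d$. For large $t$ this set is precisely invariant under $\Gamma_q$. There are finitely many inequivalent points $q$, and the ordinary set is covered by the sets $\Gamma E_q(t)$ together with the orbit of a compact set $K_t\subset\R^d\setminus F$. For these statements see \cite{Bow}.

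\emph{The thick part.} Fix $t$ and let $w\in K_t$. For all but finitely many $\gamma$, the pole $a_\gamma$ lies within $\dist(K_t,F)/2$ of $F$. Then \eqref{eq:Moebius} gives $|\gamma x-\gamma w|\asymp c_\gamma/|x-a_\gamma|$ for $x\in F$. So $\rho(\gamma w)\asymp c_\gamma$, and a point $\gamma x\in F$ nearest to $\gamma w$ satisfies $|x-a_\gamma|\ge c$. Consequently $\gamma$ maps a ball of fixed radius about $x$ into $B(\gamma w,2\rho(\gamma w))$, with derivative $\asymp\rho(\gamma w)$. By \eqref{eq:everywhere} there is a $k$ such that $\gamma w\notin Z_k$ for all these $w$ and $\gamma$. Near $F$, the set $Z_k$ is therefore covered by the sets $\Gamma E_q(t)$.

\emph{The cusps.} For some $t_0$ the orbit of $\infty$ avoids $E_q(t_0)$. By cocompactness, each coset $\gamma\Gamma_q$ thus contains an element whose pole is mapped by $\iota$ into a fixed bounded set. These elements belong to $\mathcal B(B)$ for a fixed small ball $B$ about $q$. So for large $t$ we have $E_q(t)\subset B$ and $\Gamma E_q(t)\subset\bigcup_{\psi\in\mathcal B(B)}\psi(E_q(t))$.

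For $y\in E_q(t)$ and $x=\iota y$ we have $\rho(y)\ge c\dist(x,V)|x-q|^{-2}$. The Jacobian of $\iota$ at $x$ is $|x-q|^{-2d}$. Integrating first parallel to $V$, and using $2\delta>l$, we find
\begin{align*}
 \int_{E_q(t)}\rho^{\delta-d}\dd\lambda
 &\le C\int_{\dist(x,V)>t}\dist(x,V)^{\delta-d}|x-q|^{-2\delta}\dd x\\
 &\le C\int_t^\infty s^{\delta-d}s^{l-2\delta}s^{d-l-1}\dd s\le Ct^{-\delta}.
\end{align*}
Lem.~\ref{lem:branch}\ref{B:transport} now gives (A3).

\emph{Positivity.} Take balls $B_1,B_2$ such that $4B_1$ and $4B_2$ are disjoint. Every $\gamma$ lies in $\mathcal B(B_1)$ or in $\mathcal B(B_2)$. By \eqref{eq:Moebius}, $-\ln r_\gamma$ then differs by a bounded amount from the hyperbolic distance by which $\gamma$ moves a fixed base point. The orbit growth shows that $b_{B_1}(j)+b_{B_2}(j)$ does not tend to zero. Lems.~\ref{lem:A12} and \ref{lem:branch}\ref{B:count} and Thm.~\ref{thm:main} complete the proof.
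\end{proof}

\subsection{Rational Maps}
Let $\nu$ be a conformal measure of minimal exponent. For the moment $\delta$ denotes this exponent. It equals the hyperbolic dimension of $f$, so that $0<\delta\le\dim_HF$ \cite[Ch.~12]{PU}. If $f$ is geometrically finite \cite{McM} or TCE \cite{PRL}, \cite{PR}, then $\delta=\dim_HF<2$, and $\nu$ is unique up to a factor and has no atoms.

Let $P$ be the closure of the union of the forward orbits of the critical values and of $\infty$. On a disc disjoint from $P$, every local inverse of every iterate extends to a branch. Let $\Lambda\ge2$ be a Lipschitz constant of $f$ near $F$.

Suppose that all Fatou components lie in attracting basins, as is the case for TCE maps. For small $\eta$ the set $F_{2\eta}\setminus F$ then avoids $P$. Put $K\defeq\{\eta/\Lambda\le\rho\le\eta\}$. Every $y\in F_\eta\setminus F$ has a first iterate $f^n(y)$ in $K$, and the earlier iterates lie in $F_\eta$.

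\begin{proof}[Proof of Thm.~\ref{thm:Julia}\ref{J:exist}]
Each $w\in K$ can be joined to $F$ by a finite chain of successively overlapping discs $D_0\ni w,\,D_1,\dots,D_m$ such that all $4D_i$ avoid $P$, the disc $4D_0$ avoids $F$, and $D_m$ is centred in $F$. Indeed, the Fatou component of $w$ has a boundary point outside $P$ and meets $P$ in a countable set. By compactness finitely many chains suffice.

Write $y\in F_\eta\setminus F$ as $\psi w$ with $w\in K$ and a branch $\psi$ on $4D_0$, and continue $\psi$ along the chain. By Koebe's theorem $|\psi'|\asymp|\psi'(w)|$ on all $D_i$. Hence $\rho(y)\asymp|\psi'(w)|$, and $\psi(D_m)$ lies within $C\rho(y)$ of $y$. By \eqref{eq:everywhere} it contains a copy of size $\asymp\rho(y)$. So $Z_k\cap F_\eta=\varnothing$ for suitable $C_0$ and $k$, and (A3) holds.

By Lem.~\ref{lem:bounded} the upper Minkowski dimension of $F$ is at most $\delta\le\dim_HF$, so these numbers agree. (For similar arguments on dimension see \cite{AL}, \cite{Bis}.) Thm.~\ref{thm:main} gives the local content.
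\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:Julia}\ref{J:meas} for TCE maps]
We verify (B) by cutting backward orbits where they meet critical points. This device is adapted from \cite{GS} and from the bad pull-backs of \cite{PRL}.

Fix a large $m$. No critical point in $F$ is periodic. So there is a $\tau>0$ such that, for each critical point $q\in F$, any two visits of an orbit to $B(q,\tau)$ are at least $m$ steps apart. We also require that $F_\tau$ contains no other critical points. By the TCE condition we can cover $F$ by finitely many discs $B$ such that all components of all sets $f^{-n}(4B)$ have diameter less than $\tau$. Choose $\eta$ so small that these discs cover $F_\eta$. Assign to each $z\in F_\eta$ the first of these discs which contains it, and call it $B_z$.

Let $y\in F_\eta\setminus F$, put $y_j\defeq f^j(y)$, and let $y_n$ be the first iterate in $K$. We mark some of the times $0,\dots,n$, starting with $n$. If $j$ is marked, pull $4B_{y_j}$ back along the orbit. Mark the largest $i<j$ at which the pull-back contains a critical point, if there is one, and continue from $i$. Let $E$ be the set of all $y$ for which the time $0$ is marked. For any $y$, if $j$ is its smallest marked time, then $y_j\in E$ and $y=\psi(y_j)$ with $\psi\in\mathcal B(B_{y_j})$. So only the integral in (B) remains to be estimated.

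Fix $w\in K$ and $n$. Suppose that $j$ is marked and $y_j$ is known. Given the next marked time $i$ and a critical point met at that time, the pull-back is determined. It is mapped onto $4B_{y_j}$ with degree at most $\deg f$, which leaves at most $\deg f$ choices for $y_i$. Marked times belonging to the same critical point are at least $m$ apart, and there are fewer than $2\deg f$ critical points. Hence the number of $y\in E$ which first enter $K$ at $y_n=w$ is at most
\[
 (1+m\deg f)^{2(n/m+1)\deg f}\le C\theta^{-\delta n/2},
\]
provided that $m$ was chosen large enough.

For each such $y$ we have $\rho(y)\le C\theta^n$ by the TCE condition. Koebe's theorem on $B(w,\rho(w))$ gives $|(f^n)'(y)|^{-1}\le C\rho(y)$. A change of variables now yields
\[
 \int_E\rho^{\delta-2}\dd\lambda=\int_K\sum_n\sum_y\frac{\rho(y)^{\delta-2}}{|(f^n)'(y)|^2}\dd\lambda(w)\le C\sum_n\theta^{\delta n/2}<\infty.
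\]

It remains to prove positivity. There is an ergodic invariant probability measure $\mu\ll\nu$ \cite{PRL}, and its Lyapunov exponent is positive \cite{PRS}. Along almost every backward orbit of such a measure, some disc about the starting point can be pulled back univalently for all times \cite[Ch.~11]{PU}. By the ergodic theorem there are thus $r,c>0$ and a set of positive $\nu$-measure with the following property. For all large $n$ and each $x$ in this set, there are at least $cn$ times $i\le n$ such that a branch of $f^{-i}$ on $B(f^i(x),r)$ sends $f^i(x)$ to $x$.

Cover $F$ by finitely many discs $B$ of radius $r/5$. The branches just described belong to the families $\mathcal B(B)$ and satisfy $\Lambda^{-n}\le r_\psi\le C$. Integration over $x$ gives $\sum_B\sum_{|j|\le Cn}b_B(j)\ge cn$. So Lem.~\ref{lem:branch}\ref{B:count} applies to one of these discs.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:Julia}\ref{J:meas} for geometrically finite maps]
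Here $P\cap F$ is finite, its periodic points are repelling or parabolic, and every Fatou orbit converges to a cycle in $P$. Let $h$ be an iterate of $f$ which maps each point of $P\cap F$ to a fixed point of $h$, with multiplier one in the parabolic case. We use the local theory of such fixed points from \cite[\S\S8, 10]{Mil}.

Fix a small $\tau$. Cover the points of $F$ at distance at least $\tau$ from $P\cap F$ by finitely many discs $B$ with $4B\cap P=\varnothing$, and let $H$ be their union. Choose $\eta$ such that every point of $F_\eta\setminus H$ has distance less than $\tau$ from $P\cap F$. Let $E$ be the set of all $z\in(H\cup F_\eta)\setminus F$ with $h^n(z)\notin H$ for all $n\ge1$.

A Fatou orbit visits $H$ only finitely often. So each $y\in F_\eta\setminus F$ either lies in $E$, or is the image under a branch of the last point of its orbit in $H$, and that point lies in $E$. For the first case we add finitely many further discs covering $F$ and use the identity branch. Thus (B) follows once $\int_E\rho^{\delta-2}\dd\lambda<\infty$ is shown.

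Let $z\in E$ be close to $F$. Then $y\defeq h^2(z)$ lies in $B(q,\tau)$ for a fixed point $q\in P\cap F$. The orbit of $y$ either stays in $B(q,\tau)$ or first leaves it at a point outside $F_\eta$. Let $E_q$ be the set of all Fatou points $y\in B(q,\tau)$ with this property. Let $z$ be near the preimage $q'$ of $q$, at which $h^2$ has local degree $m$. Then $|(h^2)'(z)|\asymp|y-q|^{1-1/m}$, and Koebe's theorem gives $\rho(z)\ge c\rho(y)/|(h^2)'(z)|$. So it suffices to show that
\begin{equation}\label{eq:petal}
 \int_{E_q}\rho(y)^{\delta-2}|y-q|^{-\delta(1-1/m)}\dd\lambda(y)<\infty.
\end{equation}
Wherever $\rho(y)\ge c|y-q|$, the integrand is at most $C|y-q|^{\delta/m-2}$, which is integrable. If $q$ is repelling, then linearisation shows that this covers all of $E_q$.

If $q$ is parabolic with $l$ repelling directions, then it covers all points outside fixed narrow sectors about these directions. In such a sector we use a Fatou coordinate $w$, in which $h$ is $w\mapsto w+1$ and $\operatorname{Re}w<-1$. We have $|y-q|\asymp|w|^{-1/l}$ and $|\mathrm dy/\mathrm dw|\asymp|w|^{-1-1/l}$. The set $F$ corresponds to a non-empty periodic subset of a horizontal strip. By periodicity, the points of $E_q$ have distance at least $c(1+|\operatorname{Im}w|)$ from this subset. Hence the sector contributes at most
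\[
 C\int_{\operatorname{Re}w<-1}(1+|\operatorname{Im}w|)^{\delta-2}|w|^{-\sigma}\dd\lambda(w),\qquad\sigma\defeq\delta\Big(1+\frac1{lm}\Big),
\]
to \eqref{eq:petal}. Let $F^n$ be the part of $F$ near $q'$ which corresponds to $-n-1\le\operatorname{Re}w<-n$. By conformality $\nu(F^n)\asymp n^{-\sigma}$ for large $n$. Since $\nu$ is finite, $\sigma>1$. The last integral is therefore at most $C\int_0^\infty(1+s)^{\delta-1-\sigma}\dd s$, which is finite because $\sigma>\delta$. This proves (B).

We turn to positivity. As $\nu$ has no atoms, almost every $x\in H\cap F$ returns to $H$ infinitely often under $h$. Each return corresponds to a branch in some $\mathcal B(B)$. By Lem.~\ref{lem:branch}\ref{B:count}, the derivatives at the return times tend to infinity.

Let $\xi(x)$ be the logarithm of the modulus of the derivative of the first return map. On the sets $F^n$ we have $\xi\le C\ln n$. Near a preimage of a repelling point $q$ we have $\xi\le Cn$ on the $n$-th of a sequence of annuli whose measures decay exponentially. Elsewhere $\xi$ is bounded above. Thus $\sum_{i\ge0}\nu\{\xi\ge i\}<\infty$.

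Let $j\in\mathbb N$. For almost every $x\in H\cap F$, consider the visit to $H$ just before the first return at which the derivative exceeds $\ee^j$. If the derivative at that visit lies in $(\ee^{j-i-1},\ee^{j-i}]$, then $\xi\ge i$ at the point visited. Summing over the corresponding branches gives
\[
 0<\nu(H)\le C\sum_{i\ge0}\nu\{\xi\ge i\}\sum_B\sum_{|j'-(j-i)|\le C}b_B(j').
\]
If all $b_B(j)$ tended to zero as $j\to\infty$, then by dominated convergence so would the right-hand side. Hence Lem.~\ref{lem:branch}\ref{B:count} gives \eqref{eq:pos}, and Thm.~\ref{thm:main} completes the proof.
\end{proof}

\end{document}
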